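\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sR}{\mathsf{R}}
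\newcommand{\sT}{\mathsf{T}}
\newcommand{\Chow}{\mathrm{CH}}
\newcommand{\Corr}{\mathrm{Corr}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\bXi}{\overline{\Xi}}

\begin{document}
\title[Motivic Beauville decompositions]{Motivic Beauville decompositions for Lagrangian compactified Jacobian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bae, Maulik, Shen, and Yin constructed a Fourier-stable multiplicative splitting of the perverse filtration on the cohomology of a Beauville--Mukai system. They conjectured that every Lagrangian compactified Jacobian fibration has such a splitting at the level of relative Chow motives, induced by an $\sltwo$-triple.

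We construct the motivic triple and the Fourier-stable motivic decomposition for all these fibrations, compact or not, and we prove the accompanying conjecture on Chern classes. The homological realization of the decomposition is multiplicative. For Beauville--Mukai and Hitchin systems over the locus of integral curves, the decomposition is also multiplicative on the Chow ring, and on the absolute Chow motive when the total space is compact. Multiplicativity in the Chow group of the relative triple product is not proved.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Varieties are complex, Chow groups have rational coefficients, and symplectic forms are algebraic. By Beauville \cite{B} and Deninger--Murre \cite{DM}, the relative Chow motive of a principally polarized abelian scheme has a multiplicative decomposition which is reflected by the Fourier transform. K\"unnemann \cite{Kun} showed that its summands are the weight spaces of an $\sltwo$-triple. This paper extends the triple and the decomposition to Jacobians of singular curves.

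Let $p: C\to B$ be a flat projective family of integral locally planar curves of arithmetic genus $g\geq 1$ over a nonsingular quasi-projective variety. Let
\[
\pi: X=\overline{J}_C\to B
\]
be its compactified Jacobian. \emph{We always assume that $X$ is nonsingular.} Arinkin's Poincar\'e sheaf \cite{A} defines an invertible element $\FF$, the Fourier transform, of the graded algebra of relative correspondences
\[
\Corr^*_B(X,X)=\Chow_{\dim X-*}(X\times_BX).
\]
Our starting point is the following theorem of Bae, Maulik, Shen, and Yin.

\begin{thm}[{\cite[Theorems 0.3 and 0.5]{BMSY}}]\label{th:old}
Suppose that $C\to B$ is the complete linear system of an irreducible curve class on a $K3$ surface. Then the perverse filtration on $H^*(X,\BQ)$ has a Fourier-stable multiplicative splitting, induced by an $\sltwo$-triple of algebraic operators.
\end{thm}

They call such a splitting a \emph{generalized Beauville decomposition}, and show that it need not exist for families of nodal curves. They expect it to exist whenever $\pi$ is Lagrangian, and to be motivic in the following sense.

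\begin{conj}[{\cite[Conjectures 3.1, 3.2, 3.6]{BMSY}}]\label{conj}
If $\pi$ is Lagrangian, there is an $\sltwo$-triple $(e_0,h_0,f_0)$ in $\Corr^*_B(X,X)$, of degrees $1,0,-1$, which induces a decomposition of the relative Chow motive
\begin{equation}\label{dec}
\fh(X/B)=\bigoplus_{i=0}^{2g}\fh_i,\qquad \fh_i=(X,\fp_i,0),\qquad h_0\circ\fp_i=(i-g)\fp_i .
\end{equation}
Its homological realization splits the perverse filtration on $R\pi_*\BQ$, and
\begin{enumerate}
\item[(a)] $\fp_j\circ\FF\circ\fp_i=0$ for $i+j\neq 2g$;
\item[(b)] $\fp_k\circ[\Delta^{\mathrm{sm}}_{X/B}]\circ(\fp_i\times\fp_j)=0$ in $\Chow_*(X\times_BX\times_BX)$ for $i+j\neq k$, where $\Delta^{\mathrm{sm}}_{X/B}$ is the small diagonal;
\item[(c)] $c_{2i}(X)\in\Chow^{2i}(\fh_{2i})$ for all $i$.
\end{enumerate}
\end{conj}

The conjecture is verified in \cite{BMSY} for elliptic $K3$ surfaces. To state our results, let $\Sigma\subset C$ be the critical scheme of $p$. Let $\theta\in\Chow^1(X)$ be the class which equals $-\frac12p_*(c_1(\CF)^2)$ on the locus of line bundles, where $\CF$ is the universal sheaf. Put
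\begin{equation}\label{triple}
\Theta=\theta-\tfrac1{24}\pi^*p_*[\Sigma],\quad e_0=\Delta_{X/B*}\Theta,\quad f_0=-\FF^{-1}\circ e_0\circ\FF,\quad h_0=[e_0,f_0].
\end{equation}
Integrals of products of normalized Chern characters of $\CF$ are called \emph{tautological classes}. They come with a weight, defined in Section \ref{s:taut}.

\begin{thm}\label{th:main}
Let $\pi$ be Lagrangian. Then $f_0$ has degree $-1$, and $(e_0,h_0,f_0)$ is an $\sltwo$-triple in $\Corr^*_B(X,X)$. It induces a decomposition \eqref{dec} whose realization splits the perverse filtration. Moreover:
\begin{enumerate}
\item[(a)] Conjecture \ref{conj}(a) holds.
\item[(b)] Conjecture \ref{conj}(b) holds in the Borel--Moore homology of $X\times_BX\times_BX$. On relative Chow motives, multiplication by a tautological class of weight $j$ maps $\fh_i$ to a Tate twist of $\fh_{i+j}$.
\item[(c)] Conjecture \ref{conj}(c) holds. In fact, multiplication by $c_k(X)$ maps $\fh_i$ to $\fh_{i+k}(k)$.
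\end{enumerate}
\end{thm}

In particular, Theorem \ref{th:old} holds for every Lagrangian compactified Jacobian fibration. This includes the elliptic locus of the Hitchin system, a case singled out in \cite{BMSY}. The homological part of (b) rests on a recent theorem of Maulik, Shen, and Yin \cite{MSY2}, who showed that $R\pi_*\BQ$ has \emph{some} multiplicative decomposition. No other statement here depends on that theorem.

In the main examples we also obtain multiplicativity for all Chow classes.

\begin{thm}\label{th:surf}
Let $B$ be an open subset of the Hilbert scheme of curves on a nonsingular projective surface $S$. Assume that the curves $C_b$ all lie in an open subset of $S$ carrying a symplectic form. Then the cycles of Conjecture \ref{conj}(b) vanish in $\Chow_*(X\times(X\times_BX))$, and
\[
\Chow^*(\fh_i)\cdot\Chow^*(\fh_j)\subset\Chow^*(\fh_{i+j}).
\]
\end{thm}

This applies to curves on $K3$ and abelian surfaces and to spectral curves. For the Beauville--Mukai system it lifts the whole of Theorem \ref{th:old} to the absolute Chow motive, which is the weaker form of the conjecture formulated in \cite[Section 3.1]{BMSY}. The one part of Conjecture \ref{conj} that we leave open is (b) modulo rational equivalence on $X\times_BX\times_BX$.

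The construction uses the symplectic form only at the singular points of the curves. We call $C\to B$ \emph{unimodular} if the rank $2$ bundle $\Omega_{C/B}|_{\Sigma_{\mathrm{red}}}$ has trivial determinant. This condition puts no restriction on $\dim B$, and it holds when $\pi$ is Lagrangian (Lemma \ref{l:lag}).

\begin{thm}\label{th:uni}
For a unimodular family, all assertions of Theorem \ref{th:main} hold, except possibly the first sentence of (b), and (c). In particular $\Theta^{g+1}=0$ in $\Chow^*(X)$.
\end{thm}

Some hypothesis is needed. The class $\Theta$ is relatively ample \cite{E}, and in the examples of \cite[Section 4]{BMSY} no relatively ample divisor has vanishing $(g+1)$-st power.

\section{Fourier transforms and Hecke correspondences}

This section proves the two geometric facts on which the paper rests. The Mukai vector of the Hecke correspondence has pure degree, and the Fourier transform exchanges this correspondence with the universal sheaf.

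\subsection{Compactified Jacobians}\label{s:jac}

Write $n=\dim X$, $\omega=\omega_{C/B}$, $\psi=c_1(\omega)$, and $\BE=p_*\omega$. Powers $C^k$ are taken over $B$, and $\int$ denotes pushforward along factors $C$. Let $\CX^d$ be the stack of rank $1$ torsion-free sheaves of degree $d$, with universal sheaf $\CF$ on $\CX^d\times_BC$. It is a $\mathbb G_m$-gerbe over the compactified Jacobian $X^d$, and $X=X^0$. Let $J\subset X$ be the group scheme of line bundles.

The maps $X^d\to B$ are flat. Their fibers are integral local complete intersections of dimension $g$, in which line bundles are dense. For $k\geq 2g-1$ the Abel map $C^{[k]}\to X^{-k}$ is smooth with fibers $\BP^{k-g}$; see \cite{AIK,AK}. The $X^d$ are \'etale locally isomorphic over $B$, so they are nonsingular, and hence so is $C^{[k]}$. Looking at a given point of $C_b$ together with $k-1$ other distinct smooth points, we see that $C$ is nonsingular. Thus the general curve is smooth, $\Sigma$ has codimension $2$ in $C$, and $X\setminus J$ has codimension $\geq2$ in $X$.

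We use two more known consequences of the nonsingularity of $X$.
\begin{itemize}
\item The \emph{Severi inequality}: the locus of curves of geometric genus $g-\delta$ has codimension $\geq\delta$ in $B$ (see \cite[Section 3]{MSY1}).
\item \emph{Full support}: $R\pi_*\BQ$ is the direct sum of the shifted intermediate extensions of the local systems $H^i(X_b,\BQ)$ from the locus of smooth curves \cite{MY,MS}.
\end{itemize}

\subsection{Unimodular families}\label{s:uni}

The cokernel $\CT$ of $dp:T_C\to p^*T_B$ is a line bundle on $\Sigma$. Over $\Sigma_{\mathrm{red}}$ the kernel of $dp$ is dual to $\Omega_{C/B}$. Taking determinants, we see that the family is unimodular if and only if $\CT\simeq\omega$ on $\Sigma_{\mathrm{red}}$.

\begin{lem}\label{l:lag}
If $\pi$ is Lagrangian, then $T_B\simeq\BE$ and $C\to B$ is unimodular.
\end{lem}

\begin{proof}
The action of $J$ and the symplectic form give a map $\pi^*\BE^\vee\to T_X\simeq\Omega_X$. Over $J$ it is an isomorphism onto $\pi^*\Omega_B$. Restriction to the zero section gives $\BE^\vee\simeq\Omega_B$, and with this identification the map is the transpose of $d\pi$. Indeed this holds on the smooth fibers, which are proper and connected, and hence everywhere. So the image of $d\pi$ at $F\in X_b$ is the annihilator of the infinitesimal stabilizer
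\[
\ker\big(H^1(C_b,\CO)\to H^1(C_b,\mathcal{E}nd(F))\big).
\]
Let $x\in C_b$ be singular, and take $F=\fm_x\otimes L$ with $L$ a line bundle of degree $1$. Then $\mathcal{E}nd(F)=\fm_x^\vee$, so by Serre duality the image of $d\pi$ is the hyperplane $H^0(\fm_x\omega)\subset\BE_b$. \'Etale locally on $B$, the rule $y\mapsto\fm_y\otimes L$ defines a $B$-morphism $C\to X$. Hence this hyperplane contains the image of $dp_x$, which is also a hyperplane. Therefore the quotient line bundles $\CT$ and $\omega$ of $p^*\BE|_{\Sigma_{\mathrm{red}}}$ coincide.
\end{proof}

\emph{From now on the family is unimodular.} The next lemma provides a substitute for an ambient symplectic surface. By Jouanolou's trick, choose a torsor $\tC\to C$ under a vector bundle with $\tC$ affine. Any base change of this map induces an isomorphism on Chow groups, and we use this identification without further mention.

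\begin{lem}\label{l:amb}
There is a smooth $B$-scheme $\tS$ containing $\tC$ as a Cartier divisor with normal bundle $\omega$.
\end{lem}

\begin{proof}
The preimage $\widetilde\Sigma$ of $\Sigma$ is affine, so the isomorphism $\CT\simeq\omega$ extends from $\widetilde\Sigma_{\mathrm{red}}$ to $\widetilde\Sigma$. Lift $\tC\to B$ to an affine Jouanolou torsor $\widetilde B$ over $B$. The graph and the origin embed $\tC$ in $M=\tC\times\widetilde B\times\mathbb A^r$, which is affine and smooth over $B$. Let $N$ be the normal bundle. The cokernel of $T_{M/B}\to N$ is $\CT$.

Lift the resulting surjection $N\to\omega|_{\widetilde\Sigma}$ to a map $N\to\omega$. For large $r$ we can make the lift surjective, by mapping the summand $\CO^r\subset N$ onto $I_{\widetilde\Sigma}\,\omega$. Choose a splitting $N=\omega\oplus U$. Extend $U$ to $M$ by the projection to $\tC$, and lift $U^\vee\to N^\vee=I_{\tC}/I_{\tC}^2$ to $I_{\tC}$. This gives a section of $U$ vanishing on $\tC$. Its relative differential $T_{M/B}\to U$ is surjective along $\tC$, because $\omega\to\CT$ is surjective. Take for $\tS$ a neighborhood of $\tC$ in its zero locus.
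\end{proof}

The rank $2$ bundle $V=T_{\tS/B}|_{\tC}/T_{\tC/C}$ satisfies $T_{C/B}=V-\omega$ in $K$-theory, so $\det V$ is trivial. Let $\pm\varepsilon$ be its Chern roots. For $a\in\BQ$ define classes on $C$ by
\[
s(a)=\frac{2\sinh(a\varepsilon/2)}{\varepsilon},\qquad \gamma=e^{\psi/2}s(1).
\]
Then $\td(V)=s(1)^{-2}$, and $s(a)$ is invertible for $a\neq0$. Since $\widetilde\Sigma$ is the zero locus of $V\to\omega$, we have $[\Sigma]=\psi^2-\varepsilon^2$.

\subsection{Fourier transforms}\label{s:four}

We call the $\mathbb G_m$-weight of a sheaf on a gerbe its \emph{twist}. On each $\CX^d$ fix a class $u\in\Chow^1(\CX^d)$ of twist $1$, for instance $c_1(E)/\operatorname{rk}E$ for a vector bundle $E$ of twist $1$. For a scheme $Y\to X^d$, the Chow group of the induced gerbe is $\Chow_*(Y)[u]$. The Chern character and the class $\tau$ of \cite[Chapter 18]{Ful} of an object of twist $w$ equal $e^{wu}$ times classes on $Y$, which we denote by $\overline\ch$ and $\overline\tau$. The same applies to products of gerbes. Tensoring with a vector bundle of twist $-w$ reduces these definitions, and Riemann--Roch, to the untwisted case; compare \cite[Section 4]{MSY1}.

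A \emph{kernel from $(d,w)$ to $(d',w')$} is a bounded coherent complex $\CK$ of twist $(-w,w')$ on $\CX^d\times_B\CX^{d'}\times_BC^k$. Its Mukai vector is
\[
v(\CK)=\td(T_{X^d})^{-1/2}\,\td(T_{X^{d'}})^{-1/2}\cap\overline\tau(\CK)\in\Chow_*(X^d\times_BX^{d'}\times_BC^k).
\]
Kernels and cycles are composed in the same way: take the external product, restrict to the diagonal of the nonsingular middle factor, and push forward. The factors $C$ of both are kept. By \cite[Theorem 18.3]{Ful}, $v$ respects composition.

By \cite{A}, the Deligne pairing $\langle F,G\rangle$ of line bundles extends to a maximal Cohen--Macaulay sheaf $\CP=\CP(F,G)$ on $\CX^d\times_B\CX^{d'}$. It is flat over both factors, and it is an invertible kernel with inverse $\CP^\vee\otimes\det\BE\,[g]$. These assertions are \'etale local on $B$, so they follow from the case $d=d'=0$. Such extensions across codimension $2$ are unique. Hence $\CP$ is symmetric, and in families
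\begin{equation}\label{bimult}
\CP(F\otimes L,G)\simeq\CP(F,G)\otimes\CP(L,G),\qquad \CP(\CO(x),G)\simeq G|_x
\end{equation}
for a line bundle $L$ and a smooth point $x$.

The twist of $\CP$ is $(d',d)$. So for all integers $d,w$ we get an invertible correspondence $\FF=v(\CP)$ from $(d,w)$ to $(-w,d)$. For $d=w=0$ this is the Fourier transform of \cite[Remark 1.1]{BMSY}. Changing its Todd normalization by an invertible class from $B$ affects none of our statements.

We normalize the Chern character of the universal sheaf by
\[
\Xi=\gamma\,\td(T_{X^d})^{-1}\cap\tau(\CF)=\sum_{j\geq0}\Xi_j,\qquad \Xi^{(b)}=\sum_jb^j\,\Xi_j,\qquad \bXi=e^{-u}\,\Xi .
\]
Here $\Xi_j$ has codimension $j$ in $\CX^d\times_BC$, and $\Xi_0$ is the fundamental class. On $\CX^d\times_B\tS$ the sheaf $\CF$ is Cohen--Macaulay of codimension $1$. So it has a resolution $W_1\to W_0$ by vector bundles of equal rank. The class $W=W_0-W_1$ has $c_1(W)=\psi$ over $\tC$. In terms of the localized Chern character,
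\begin{equation}\label{loc}
\Xi=e^{\psi/2}s(1)^{-1}\,\ch^{\mathrm{loc}}(W_1\to W_0)\cap[\CX^d\times_B\tS].
\end{equation}
The dual complex $W_0^\vee\to W_1^\vee$ resolves $\CF^\vee\otimes\omega$. Hence replacing $\CF$ by $\CF^\vee$ replaces $\Xi$ by $\Xi^{(-1)}$.

Over the locus of line bundles we have $\Xi=e^{c_1(\CF)}(1+\frac1{24}[\Sigma]+\cdots)$. Therefore $\int\Xi_1=d$, and the divisor class $\vartheta=\int\bXi_2$ on $X^d$ satisfies
\begin{equation}\label{vartheta}
\textstyle\int\Xi_2=\vartheta+du,\qquad \vartheta=-\Theta\ \text{ for } d=0.
\end{equation}

\subsection{Hecke correspondences}

Let $\CZ=\BP(\CF)\to\CX^{d+1}\times_BC$ be the stack of rank $1$ quotients. It parameterizes inclusions $F_-\subset F_+$ of colength $1$ at a point $x$. On $\CZ\times_BC$ there is an exact sequence
\begin{equation}\label{ses}
0\to\CF_-\to\CF_+\to\Gamma_*\CL\to0,
\end{equation}
where $\Gamma$ is the section given by $x$ and $\CL$ is a line bundle. The stack $\CZ$ is a gerbe over a scheme $Z$, which has a proper map
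\[
j:Z\to X^d\times_BX^{d+1}\times_BC .
\]
Subscripts $-$ and $+$ denote pullbacks from the first and second factor; in particular $T_\pm$ are the two tangent bundles. Put $\xi=c_1(\CL)+\psi/2$ and $\eta=u_+-u_-$. The class $\eta$ descends to $Z$.

For $w\in\BZ$, pulling back and pushing forward through $\CZ$ is given by a kernel $\CH_+$ from $(d,w)$ to $(d+1,w)$, and by a kernel $\CH_-$ in the opposite direction. The kernel $\CH_\pm$ is the pushforward by $j$ of a twisted line bundle with $\overline\ch=e^{\mp w\eta}$.

\begin{prop}\label{p:hecke}
The following hold.
\begin{enumerate}
\item[(a)] $Z$ is an irreducible local complete intersection of dimension $n+1$. The preimage of $\Sigma$ has codimension $\geq2$ in $Z$, and $j$ is finite.
\item[(b)] Let $A=W_+\otimes\CL^{-1}$. After base change to $\tC$, we have in $K$-theory
\[
W_-\otimes\CL^{-1}=A-2+V,\qquad T_Z=T_++V-1+A^\vee=T_-+1-A.
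\]
\item[(c)] $\gamma\, v(\CH_\pm)=j_*(e^{\mp w\eta}\cap[Z])$.
\item[(d)] $\Xi_+-\Xi_-=\Gamma_*(s(1)e^\xi\cap[\CZ])$ on $\CZ\times_BC$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Pull back the fiber of $Z$ over $x\in C_b$ along the Abel map from $C_b^{[k]}$. We get the space of nested subschemes of $C_b$ of lengths $k,k+1$ which differ at $x$. The punctual nested Hilbert scheme of the plane for lengths $l,l+1$ has dimension $l$ \cite{Ch}, and $\dim C_b^{[k-l]}=k-l$. So this space has dimension $\leq k$, and the fibers of $Z\to C$ have dimension $\leq g$.

On the other hand, $\CZ\times_C\tC$ is the zero locus of $W_1\to\CL$ in the nonsingular stack $\BP(W_0)$ over $\CX^{d+1}\times_B\tS$. By the bound above, this section is regular. Since $Z$ is isomorphic to $X^{d+1}\times_BC$ away from $\Sigma$, the first assertions follow. Two inclusions $F_-\to F_+$ with cokernel at $x$ differ by a unit on $C_b^{\mathrm{sm}}\setminus\{x\}$. There are only countably many such units up to scalars, so $j$ is finite.

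(b) Restrict \eqref{ses}, viewed over $\tS$, to the tautological section in the derived sense. The support of the last term is regularly embedded with normal bundle $V$. Hence $W_+-W_-=\CL\otimes\Lambda_{-1}V^\vee=\CL\otimes(2-V)$. The description of $\CZ$ as a zero locus gives the first formula for $T_Z$. Dualizing \eqref{ses} identifies $\CZ$ with $\BP(\CF_-^\vee\otimes\omega)$, with universal quotient $\CL^{-1}$. In the same way this gives $T_Z=T_-+V-1-W_-\otimes\CL^{-1}$, which is the second formula.

(c) By (b), $2T_Z=T_++T_-+V+A^\vee-A$. We have $\td(A^\vee-A)=e^{-c_1(A)}=e^{-\psi}$. Hence $\td(T_Z)=\gamma^{-1}\td(T_+)^{1/2}\td(T_-)^{1/2}$. Now use $\tau(\CO_Z)=\td(T_Z)\cap[Z]$.

(d) The projections from $Z$ are l.c.i.\ morphisms and $\CF$ is flat over $\CX^d$. So Riemann--Roch gives $\Xi_\pm=\gamma\,\td(T_Z)^{-1}\cap\tau(\CF_\pm)$. Apply this to \eqref{ses}.
\end{proof}

We regard $\CF$ and $\CF^\vee$ as kernels supported on the diagonal, with one factor $C$.

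\begin{prop}\label{p:wilson}
For all integers $d,w$ there are isomorphisms of kernels
\[
\CP^{-1}\circ\CF\circ\CP\simeq\CH_+\simeq\CP\circ\CF^\vee\circ\CP^{-1},\qquad
\CP^{-1}\circ\CF^\vee\circ\CP\simeq\CH_-\simeq\CP\circ\CF\circ\CP^{-1}.
\]
\end{prop}

\begin{proof}
We adapt the argument of \cite[Section 7]{A}. Let $Y=X^d\times_BX^{d+1}\times_BC$, a Gorenstein scheme of dimension $n+g+1$. The first kernel is the twisted complex
\[
\CK=Rq_*\big(\CP(F_-,G)\otimes\CF(G,x)\otimes\CP^\vee(F_+,G)\big)\otimes\det\BE\,[g]
\]
on $Y$, where $q$ forgets $G\in X^{-w}$. The three factors are flat over $X^{-w}$ with maximal Cohen--Macaulay fibers, so their product is a maximal Cohen--Macaulay sheaf. Hence $\CK\in D^{\leq0}$, and by duality $R\sHom(\CK,\CO_Y)\in D^{\leq g}$. By \eqref{bimult}, $\CK\simeq\CH_+$ over $C\setminus\Sigma$.

Let $y=(F_-,F_+,x)$ be a point of the support of $\CK$, with $x$ a singular point of $C_b$. Translate $G$ by a variable line bundle $L$ of degree $0$. By \eqref{bimult}, the pullback of $\CK$ to $Y\times_BJ$ is isomorphic to its tensor product with
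\[
\CP(F_-,L)\otimes L|_x\otimes\CP(F_+,L)^{-1}.
\]
Take a cohomology sheaf of $\CK$ which is nonzero at $y$, restrict to $\{y\}\times J_b$, and take determinants. We find that this line bundle is torsion on $\{y\}\times J_b$. Pulling back by an Abel map $C_b^{\mathrm{sm}}\to J_b$ shows that $F_-$ and $F_+$ have the same class in $\mathrm{Pic}(C_b^{\mathrm{sm}})_\BQ$.

Let $g-\delta$ be the geometric genus of $C_b$. The kernel of $J_b\to\mathrm{Pic}(C_b^{\mathrm{sm}})_\BQ$ is a countable union of translates of the affine part of $J_b$, which has dimension $\delta$. Fix $F_-$ and $x$, and let $Q$ be the set of $F_+$ occurring in the support. The fibers of the action map $J_b\times Q\to X_b^{d+1}$ have dimension $\leq\delta$, so $\dim Q\leq\delta$. By the Severi inequality, the part of the support over $\Sigma$ has dimension $\leq n$.

Thus the support of $\CK$ has codimension $g$. Together with the two degree bounds, this shows that $R\sHom(\CK,\CO_Y)$ is concentrated in degree $g$, and then that $\CK$ is a Cohen--Macaulay sheaf of pure dimension $n+1$. Its support has no component over $\Sigma$, so it equals $j(Z)$. By Proposition \ref{p:hecke}(a), $\CH_+$ is also Cohen--Macaulay, and the two sheaves agree outside codimension $2$ in their support. Hence they are isomorphic.

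The same argument, with $F(-x)$ in place of $F(x)$, treats $\CF^\vee$. The other two isomorphisms are the transposes of these.
\end{proof}

\subsection{Relations to other work}

The shape of the triple \eqref{triple} is due to K\"unnemann and was proposed for singular fibers in \cite{BMSY}. The correction term in $\Theta$ appears there for one-nodal curves of genus $2$. The proof of Theorem \ref{th:old} uses the Looijenga--Lunts--Verbitsky algebra, so it is cohomological and needs $X$ to be compact.

For general families, the Fourier transform gives a multiplicative motivic \emph{filtration} \cite{MSY1}, and Ghosh \cite{G} proved the filtered version of Conjecture \ref{conj}(c). Bae, Feusi, Iribar L\'opez, and Molcho \cite{BFIM} obtain a motivic decomposition from multiplication by $N$ in torus rank at most one. The multiplicative decomposition of \cite{MSY2} is constructed in $D^b_c(B)$ by deformation quantization. On the cohomology of a single fiber, Fourier-stability is proved in \cite{MSY2}, and a Fourier-conjugate triple is given by Yuan \cite{Y}.

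Our tools also have predecessors. Proposition \ref{p:wilson} is the compatibility of Wilson and Hecke operators familiar from geometric Langlands; for spectral curves see \cite[Section 3]{T}. Hecke operators produce $\sltwo$-triples in \cite{Pol} for Chow groups of smooth Jacobians, and in \cite{HMMS} for the pure cohomology of Hitchin systems. The commutation relations below are a specialization of those of the elliptic Hall algebra, which has an $\mathrm{SL}_2(\BZ)$-symmetry \cite{BS}; see \cite{N} for such operators on surfaces. Deducing $\sltwo$-relations from an action of $\mathrm{SL}_2(\BZ)$ follows \cite{B2}. The new step is to play the Fourier transform against the grading by codimension, so that Propositions \ref{p:hecke} and \ref{p:wilson} force all the required relations in relative Chow groups.

\section{Proof of Theorem \ref{th:uni}}

The class $\Theta$ is a linear combination of integrals of $\Xi^{(m)}(x)\,\Xi^{(-m)}(y)$ for integers $m$. We show that the Fourier conjugates of these products have pure degree, although Section 1 describes them only for $m=\pm1$.

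\subsection{Operators}

An \emph{operator with $k$ points of type $(m,a)\in\BZ\times\BQ$} is a collection of classes
\[
A_{d,w}\in\Chow_*(X^d\times_BX^{d+m}\times_BC^k),\qquad d\in\BZ,
\]
where $A_{d,w}$ is viewed as a correspondence from $(d,w)$ to $(d+m,w+a)$. Products are given by $(A'A)_{d,w}=A'_{d+m,w+a}\circ A_{d,w}$. We label the points by variables, as in $A'(x)A(y)$. A class of dimension $n+k-i$ has \emph{degree} $i$, and degrees add under composition.

We use two kinds of operators. An \emph{integral} operator has type in $\BZ^2$ and is defined for $w\in\BZ$. A \emph{polynomial} operator is defined for $w\in\BQ$ and depends polynomially on $w$ for each $d$. Polynomial operators are determined by their values at integers $w$, so those of type in $\BZ^2$ can be regarded as integral. There are three symmetries, each of which preserves products.
\begin{itemize}
\item The rotation $\sR A=\FF A\FF^{-1}$ acts on integral operators. It sends type $(m,a)$ to $(-a,m)$.
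\item For $t\in\BQ$, the shear $(\sT_tA)_{d,w+td}=e^{t\vartheta}\circ A_{d,w}\circ e^{-t\vartheta}$ acts on polynomial operators. It sends type $(m,a)$ to $(m,a+tm)$.
\item For $\lambda\in\BQ^\times$, the dilation $(\sD_\lambda A)_{d,\lambda w}=\lambda^{\deg}A_{d,w}$ acts on polynomial operators. It sends type $(m,a)$ to $(m,\lambda a)$, and $\sD_\lambda\sT_t=\sT_{\lambda t}\sD_\lambda$.
\end{itemize}
The dilation multiplies the degree $i$ part of the coefficient of $w^l$ by $\lambda^{i-l}$. Hence an operator fixed by one $\sD_\lambda$ with $|\lambda|\neq1$ is fixed by all of them. We call such an operator \emph{pure}.

For operators with one point, we write
\[
\{A,A'\}=A''\quad\text{if}\quad A(x)A'(y)-A'(y)A(x)=\Delta_*A'',
\]
where $\Delta:C\to C^2$ is the diagonal. This determines $A''$, since $\Delta$ has a retraction. The maps $\sR$ and $\sT_t$ preserve such relations and are linear over $\Chow^*(C)$. Since $\Delta_*$ has degree $1$, a relation $\{A,A'\}=s(c)A''$ implies $\{\sD_\lambda A,\sD_\lambda A'\}=s(\lambda c)\sD_\lambda A''$.

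Let $P_{0,1}$ be multiplication by $\bXi$, that is, its pushforward along the diagonal of $X^d$. Let $P_{\pm1,0}$ be the correspondences $j_*(e^{\mp w\eta}\cap[Z])$ of Proposition \ref{p:hecke}(c). These are polynomial operators of the indicated types, and $P_{\pm1,0}$ are pure. Put
\[
P_{0,b}=\sD_bP_{0,1}\quad(b\neq0),\qquad P_{\pm1,a}=\sT_{\pm a}P_{\pm1,0}.
\]
The operators $P_{0,b}$ are fixed by all shears.

\begin{lem}\label{l:basic}
The rotation $\sR$ permutes the four basic operators cyclically:
\begin{equation}\label{rot}
P_{1,0}\mapsto P_{0,1}\mapsto P_{-1,0}\mapsto P_{0,-1}\mapsto P_{1,0}.
\end{equation}
Moreover,
\begin{equation}\label{r1}
\{P_{0,b},P_{\pm1,a}\}=\pm s(b)P_{\pm1,a+b}.
\end{equation}
\end{lem}

\begin{proof}
For \eqref{rot}, apply $\gamma\,v(-)$ to Proposition \ref{p:wilson} and use Proposition \ref{p:hecke}(c).

By applying dilations and shears, it suffices to prove \eqref{r1} for $a=0$ and $b=1$. By Proposition \ref{p:hecke}(d), the left side is then $\pm s(1)\,j_*(e^{\xi-u_\pm\mp w\eta}\cap[Z])$. Integrating the codimension $2$ part of Proposition \ref{p:hecke}(d) and using \eqref{vartheta} gives
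\[
(\vartheta_+-\vartheta_-)\cap[Z]=(\xi-u_+-d\eta)\cap[Z].
\]
By the definition of the shear, $P_{\pm1,1}=j_*(e^{\xi-u_\pm\mp w\eta}\cap[Z])$, as required.
\end{proof}

\subsection{Rotating the Hecke operators}

The next proposition is a formal consequence of Lemma \ref{l:basic}.

\begin{prop}\label{p:rot}
The operators above extend to a family of polynomial operators $P_{m,a}$, indexed by the nonzero $(m,a)\in\BZ\times\BQ$, such that
\[
\sD_\lambda P_{m,a}=P_{m,\lambda a},\qquad \sT_tP_{m,a}=P_{m,a+tm},\qquad \sR P_{m,a}=P_{-a,m}\ \text{ for }a\in\BZ .
\]
Up to an invertible class on $C$, each $P_{m,0}$ is an iterated bracket of operators $P_{\pm1,a}$.
\end{prop}

\begin{proof}
\textbf{Step 1.} Let $\alpha,\beta\in\{\pm1\}$. Apply $\sR$ to $\{P_{0,\beta},P_{\alpha,0}\}=s(\alpha\beta)P_{\alpha,\beta}$ and compare with \eqref{r1}. This gives $\sR P_{\alpha,\beta}=P_{-\beta,\alpha}$. Next apply $\sR$ to $\{P_{0,1},P_{1,-1}\}=s(1)P_{1,0}$. We obtain $\{P_{-1,0},P_{1,1}\}=s(1)P_{0,1}$, and dilations and shears give
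\begin{equation}\label{r2}
\{P_{-1,a},P_{1,b}\}=s(a+b)P_{0,a+b},\qquad a+b\neq0 .
\end{equation}
Relations \eqref{r1} and \eqref{r2} are unchanged when every index $v$ is replaced by $-v$. They generate $P_{\pm1,a}$ and $P_{0,a}$, for integers $a$, from the four operators in \eqref{rot}. Hence $\sR^2P_v=P_{-v}$ for these indices.

For $m\in\BZ$ and $\beta\in\{0,\pm1\}$, not both zero, define the integral operator $Q_{m,\beta}=\sR^{-1}P_{-\beta,m}$, of type $(m,\beta)$. We have shown that $Q_{m,\beta}=P_{m,\beta}$ for $|m|\leq1$. Rotating \eqref{r1} and \eqref{r2} gives
\begin{align}
\{Q_{a,1},Q_{b,0}\}&=s(b)\,Q_{a+b,1},\label{q1}\\
\{Q_{a,1},Q_{b,-1}\}&=s(a+b)\,Q_{a+b,0}.\label{q2}
\end{align}

\textbf{Step 2.} We prove by induction on $m\geq1$ that $Q_{m,0}$ is polynomial and pure, and that $Q_{m,1}=\sT_{1/m}Q_{m,0}$. This holds for $m=1$. Assume it for $m$, and put $P_{m,a}=\sT_{a/m}Q_{m,0}$. By \eqref{q1},
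\[
\{P_{m,1},P_{1,0}\}=s(1)Q_{m+1,1},
\]
so $Q_{m+1,1}$ is polynomial. Write $Q_{m+1,1}=\sT_{1/(m+1)}G$. Applying $\sT_b\sD_{a-mb}$ to the last relation gives
\begin{equation}\label{r3}
\{P_{m,a},P_{1,b}\}=s(a-mb)\,\sT_{(a+b)/(m+1)}\,\sD_{a-mb}\,G,\qquad a\neq mb .
\end{equation}
We know two other cases of this bracket. By \eqref{q1} and \eqref{q2},
\[
\{P_{1,1},P_{m,0}\}=s(m)Q_{m+1,1},\qquad \{P_{m,1},P_{1,-1}\}=s(m+1)Q_{m+1,0}.
\]
Comparing with \eqref{r3} at $(a,b)=(0,1)$ and $(1,-1)$, we find
\[
\sD_{-m}G=G,\qquad Q_{m+1,0}=\sD_{m+1}G .
\]
It remains to show that $G$ is pure. For $m\geq2$ this follows from the first equation.

Let $m=1$. Apply the derivation $[\int P_{0,1},-]$ to $\{P_{1,1},P_{1,-1}\}=s(2)Q_{2,0}$. By \eqref{r1} on the left, and \eqref{q1} with $(a,b)=(0,2)$ on the right, we get
\[
s(1)\{P_{1,2},P_{1,-1}\}+s(1)\{P_{1,1},P_{1,0}\}=s(2)^2Q_{2,1}.
\]
By \eqref{r3} this says $s(1)s(3)\sD_3G+s(1)^2G=s(2)^2G$. Since $s(2)^2-s(1)^2=s(1)s(3)$, we conclude that $\sD_3G=G$. This completes the induction.

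\textbf{Step 3.} The same argument with all indices negated treats $m\leq-1$. Define $P_{m,a}=\sT_{a/m}Q_{m,0}$ for all $m\neq0$. The formulas for $\sD_\lambda$ and $\sT_t$ and the last assertion of the proposition are now clear. We have $\sR P_{m,0}=P_{0,m}$ by definition, and $\sR P_{0,a}=\sR^{-1}P_{0,-a}=P_{-a,0}$ by Step 1. Finally, dilating the case $(0,m)$ of \eqref{q1}, or its version with negated indices, gives
\[
\{P_{0,a},P_{m,0}\}=s(ma)P_{m,a}\qquad(ma\neq0).
\]
For $a\in\BZ$, applying $\sR$ yields $s(ma)\sR P_{m,a}=\{P_{-a,0},P_{0,m}\}=s(ma)P_{-a,m}$.
\end{proof}

\subsection{The $\sltwo$-triple}\label{s:sl2}

For nonzero $v_1,\dots,v_k\in\BZ^2$ with sum zero, put
\[
\langle v_1,\dots,v_k\rangle=\big(P_{v_1}(x_1)\cdots P_{v_k}(x_k)\big)_{0,0}\in\Chow_*(X\times_BX\times_BC^k).
\]
On these classes $\sR$ acts as $\Ad\FF$, and $\sT_t$ acts as $\Ad\exp(-te_0)$ by \eqref{vartheta}. By Proposition \ref{p:rot}, $\sR$ and $\sT_1$ act on the indices through the standard generators of $\mathrm{SL}_2(\BZ)$. If all $v_i$ lie in $\BZ\times0$, the class is fixed by the dilations, so it has degree $0$.

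Fix $o\in\Chow^1(C)$ of degree $1$ on the fibers. For primitive $v\in\BZ^2$, the class $\langle rv,-rv\rangle$ is polynomial in the nonzero integer $r$. This is clear for $v=(0,1)$, and follows in general by symmetry. Let $E_v\in\Corr^*_B(X,X)$ be the coefficient of $r^2$ in $\iint o(x_2)\langle rv,-rv\rangle$. Since $\int\bXi_0=\int\bXi_1=0$ on $X$, we have
\[
E_{0,\pm1}=\iint o(x_2)\big(\bXi_2(x_1)-\bXi_1(x_1)\bXi_1(x_2)+\bXi_2(x_2)\big)=-e_0 .
\]
Rotating, we get $f_0=E_{\pm1,0}$. Each integration lowers the degree by $1$, and $o$ raises it by $1$. Therefore \emph{$f_0$ has degree $-1$}. We also get
\begin{equation}\label{fconj}
\sR e_0=-f_0,\qquad \sR f_0=-e_0,\qquad \sR h_0=-h_0 .
\end{equation}

The automorphism $\sT'=\sR\sT_1\sR^{-1}=\Ad\exp(f_0)$ acts on indices by $(m,a)\mapsto(m-a,a)$. Thus $\sT'E_{0,1}=E_{-1,1}=\sT_{-1}E_{-1,0}$, which reads
\[
-\exp(\ad f_0)\,e_0=\exp(\ad e_0)\,f_0 .
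\]
The parts of degree $1$ and $-1$ of this identity are $[h_0,e_0]=2e_0$ and $[h_0,f_0]=-2f_0$. So $(e_0,h_0,f_0)$ is an $\sltwo$-triple.

Since $\dim X\times_BX=n+g$, we have $f_0^{g+1}=0$. Hence the algebra generated by the triple is a quotient of $U(\sltwo)/(f^{g+1})=\prod_{k\leq g}\mathrm{End}(\mathrm{Sym}^k\BQ^2)$. It follows that $e_0^{g+1}=0$, so $\Theta^{g+1}=0$. It also follows that $h_0$ is semisimple with integer eigenvalues in $[-g,g]$. Its eigenprojectors $\fp_i$ give \eqref{dec}, and \eqref{fconj} gives Conjecture \ref{conj}(a).

Now pass to the realization on $R\pi_*\BQ$ \cite{CH}. On the cohomology of a smooth fiber, $e_0$ is the Lefschetz operator of a polarization and $f_0$ has cohomological degree $-2$. This cohomology is a sum of irreducible graded $\sltwo$-modules, and by hard Lefschetz each is centered in degree $g$. So $h_0$ acts on $H^i(X_b,\BQ)$ by $i-g$. By full support, the realization $K_i$ of $\fh_i$ is the shifted intermediate extension of $H^i(X_b,\BQ)$. Thus \eqref{dec} splits the perverse filtration.

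In particular $1\in\Chow^0(\fh_0)$. We note also that
\begin{equation}\label{h0}
\Chow^*(\fh_0)\subset\pi^*\Chow^*(B).
\end{equation}
Indeed, the left side is the image of $f_0^g$, which is a multiple of $[X\times_BX]$ for dimension reasons.

\subsection{Tautological classes}\label{s:taut}

The class $u$ on $\CX^0$ can be changed by any divisor class on $X$. Choose it so that $\int o\,\bXi_1=0$. A \emph{tautological class of weight $j$} is a linear combination of classes
\[
\int\alpha\cap\bXi_{j_1}(x_1)\cdots\bXi_{j_k}(x_k)\in\Chow^*(X),\qquad j_1+\dots+j_k=j,
\]
where $\alpha$ is any Chow class on the nonsingular absolute product $C\times\dots\times C$.

The triple acts on $\Chow_*(X\times_BX\times_BC^k)$ by commutators, and this module is a sum of finite-dimensional representations. Call an element \emph{balanced} if its degree $i$ part has $\ad h_0$-weight $i$ for every $i$.

\begin{prop}\label{p:taut}
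Multiplication by $\bXi_{j_1}(x_1)\cdots\bXi_{j_k}(x_k)$ is balanced. Hence multiplication by a tautological class of weight $j$ has $\ad h_0$-weight $j$.
\end{prop}

\begin{proof}
The Weyl element $\sT_1\sT'\sT_1$ maps the part of degree $i$ and weight $l$ isomorphically to the part of degree $i-l$ and weight $-l$. On indices it sends $(0,b)$ to $(-b,0)$. So it maps $\langle(0,b_1),\dots,(0,b_k)\rangle$ to a class of degree $0$. Therefore $\prod\bXi^{(b_i)}(x_i)$ is balanced for nonzero integers $b_i$ with sum zero. By scaling, the same holds for rational $b_i$.

Now let $b_1,\dots,b_k$ be positive, with sum $b$. Add $r$ more points with exponent $-b/r$, and integrate each of them against $o$. This preserves degrees and weights, so
\[
\prod_i\bXi^{(b_i)}(x_i)\cdot\Big(1+\sum_{l\geq2}(-b/r)^l\textstyle\int o\,\bXi_l\Big)^r
\]
is balanced for all $r\geq1$. This is a polynomial in $1/r$ with constant term $\prod\bXi^{(b_i)}(x_i)$, which is therefore balanced. Taking coefficients in the $b_i$ proves the first assertion. The second follows because $\ad h_0$ commutes with $\alpha\cap-$ and with integration.
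\end{proof}

This completes the proof of Theorem \ref{th:uni}.\qed

\section{Proofs of Theorems \ref{th:main} and \ref{th:surf}}

By Lemma \ref{l:lag} and Theorem \ref{th:uni}, two assertions of Theorem \ref{th:main} remain: homological multiplicativity and the location of the Chern classes.

\subsection{Homological multiplicativity}

Let $\pi$ be Lagrangian and write $K=R\pi_*\BQ=\bigoplus K_i$ as in Section \ref{s:sl2}. By \cite[Theorem 0.7]{MSY2}, there is a decomposition $K=\bigoplus K_i'$ into shifted perverse cohomology sheaves for which the cup-product maps $K_i'\otimes K_j'$ to $K'_{i+j}$. Let $D$ act by $i$ on $K_i'$; it is a derivation of the cup-product. We must show that $h_0+g$ is a derivation.

We use two facts about the $\sltwo$-module $\bigoplus_k\Hom(K,K[k])$. First, an endomorphism of $K$ which vanishes on perverse cohomology has only negative weights, because $\Hom(K_i,K_j)=0$ for $j>i$. Second, an element killed by $(\ad e_0)^r$ has only weights $\geq1-r$.

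Let $\iota$ be the algebra involution of $K$ induced by $F\mapsto F^\vee$. It commutes with $e_0$, and by full support it acts by $(-1)^i$ on the $i$-th perverse cohomology. So $\iota-\sum(-1)^i\fp_i$ commutes with $e_0$ and vanishes on perverse cohomology. By the two facts, it is zero.

The commutator $[D,e_0]$ is the cup-product with $D(\Theta)$, so it commutes with $e_0$. Hence $N=D-h_0-g$ is killed by $(\ad e_0)^2$. It also vanishes on perverse cohomology. So $N$ has weight $-1$, and $\iota N\iota=-N$. Therefore
\[
h_0+g=\tfrac12(D+\iota D\iota)
\]
is a derivation. As $\Hom(K\otimes K,K)=H^{\mathrm{BM}}_{2n}(X\times_BX\times_BX,\BQ)$, this proves Theorem \ref{th:main}(b).

\subsection{Chern classes}

We express $\ch(T_X)$ in terms of $\Xi$. For a $B$-scheme $Y$, pull back to $\tC\times_B\tC$ and apply the refined Gysin map of the diagonal $\tS\to\tS\times_B\tS$. This defines
\[
\Delta^!:\Chow_i(Y\times_BC^2)\to\Chow_{i-2}(Y\times_BC).
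\]
It commutes with proper pushforward and Gysin maps in $Y$, and hence with relative correspondences. Localized Chern characters are bivariant classes. So if $Y$ maps to $X^d$ and $\beta$ is a class on $Y\times_BC$, then \eqref{loc} gives
\begin{equation}\label{gysin}
\begin{aligned}
\Delta^!\big(\Xi(x)\beta(y)\big)&=e^{\psi/2}s(1)^{-1}\ch(W)\cap\beta,\\
\Delta^!\big(\Xi^{(-1)}(x)\beta(y)\big)&=-e^{-\psi/2}s(1)^{-1}\ch(W^\vee)\cap\beta .
\end{aligned}
\end{equation}
On each $X^d$, define $\rho=\int\Delta^!\big(\Xi^{(-1)}(x)\,\Xi(y)\big)$.

\begin{prop}\label{p:chern}
For a unimodular family, $\ch(T_X)=\rho+2+\pi^*\ch(T_B-\BE)$.
\end{prop}

\begin{proof}
By Proposition \ref{p:hecke}(d), $\Xi_+^{(-1)}-\Xi_-^{(-1)}=-\Gamma_*(s(1)e^{-\xi}\cap[\CZ])$. Using \eqref{gysin} and Proposition \ref{p:hecke}(b, d), we compute on $Z$:
\begin{align*}
\rho_+-\rho_-&=\int\Delta^!\Big(\Xi_+^{(-1)}(x)\,(\Xi_+-\Xi_-)(y)+(\Xi_+^{(-1)}-\Xi_-^{(-1)})(x)\,\Xi_-(y)\Big)\\
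&=-\ch(A^\vee+W_-\otimes\CL^{-1})\cap[Z]=\ch(T_+-T_-)\cap[Z].
\end{align*}
So multiplication by $\kappa=\ch(T_{X^d})-\rho$ is an operator of type $(0,0)$ which commutes with all $P_{\pm1,a}$. By Proposition \ref{p:rot} it commutes with all $P_{m,0}$. On $X$ it therefore commutes with $f_0$, and so with $h_0$. Hence $\kappa\in\Chow^*(\fh_0)$, and by \eqref{h0} it is pulled back from $B$.

We compute it on the zero section. There $T_X=T_B+\BE^\vee$, $W=1-\omega^{-1}$, and $\Xi=\gamma\,\td(T_{C/B})$. By \eqref{gysin} and Riemann--Roch, $\rho$ restricts to
\[
\int(e^\psi-1)\,\td(T_{C/B})=\ch(\BE+\BE^\vee)-2 .
\]
This gives the formula.
\end{proof}

The map $\int\Delta^!$ preserves degrees, so multiplication by $\rho$ is balanced by Proposition \ref{p:taut}. If $\pi$ is Lagrangian, then $\ch(T_X)=\rho+2$ by Lemma \ref{l:lag}. Products of balanced elements are balanced, so multiplication by $c_k(X)$ has $\ad h_0$-weight $k$. This proves (c) and completes the proof of Theorem \ref{th:main}.\qed

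\subsection{Curves on symplectic surfaces}

We turn to Theorem \ref{th:surf}. The family is unimodular, because $\Omega_{C/B}$ agrees with $\Omega_S$ along $\Sigma$. The variety $X$ is open in a moduli space of stable sheaves on $S$, and has dimension $2g$. We use Markman's formula for the diagonal to show that every class is tautological. For Hilbert schemes of points, multiplicativity was deduced from tautological generation in \cite{NOY}.

The formula takes the following form \cite[Lemma 4]{Mar}; its proof is valid in the Chow ring, as observed in \cite{MZ}. Let $U_0\to U_1\to U_2$ be a complex of vector bundles on a nonsingular variety, with $U_1-U_0-U_2$ of rank $2g-2$. Suppose that the cokernels of $U_1\to U_2$ and $U_1^\vee\to U_0^\vee$ are line bundles on a nonsingular subvariety of codimension $2g$. Then the class of this subvariety is $c_{2g}(U_1-U_0-U_2)$.

\begin{prop}\label{p:gen}
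For every nonsingular quasi-projective variety $T$, the group $\Chow^*(X\times T)$ is spanned by tautological classes of the family $C\times T\to B\times T$.
\end{prop}

\begin{proof}
Choose an ample line bundle $H$ on $S$ with $k=H\cdot C_b\geq2g-1$. Let $Y$ be a resolution of the closure of $C^{[k]}$ in the projective scheme of pairs $(\zeta\subset C')$, where $C'$ is an effective divisor on $S$ and $\zeta$ has length $k$. It carries a flat family $\CG$ of pure sheaves $I_{\zeta/C'}\otimes H$. On the preimage $Y^\circ$ of $B$, this family defines a proper surjection $\phi:Y^\circ\to X$.

Let $y\in Y$ and $F\in X$. A nonzero map between $\CG_y$ and $F$, in either direction, forces the support of $F$ to lie in $C'_y$. The two curves have the same degree, so they are equal. Then $y\in Y^\circ$, and $\phi(y)=F$ by stability. Since $F\otimes K_S\simeq F$, both $\Hom(\CG_y,F)$ and $\mathrm{Ext}^2(\CG_y,F)$ vanish off the graph of $\phi$.

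Represent the relative $R\Hom_S(\CG,\CF)$ by a complex $U_0\to U_1\to U_2$. The two cokernels in Markman's formula are relative $\mathrm{Ext}^2$-sheaves, which commute with base change. On $X\times X$ they are twisted line bundles on the diagonal \cite{Mar}. So here they are line bundles on the graph of $\phi$. Thus the graph has class $c_{2g}(-R\Hom_S(\CG,\CF))$. We apply this on the nonsingular quotient stack $Y\times\CX^0$, whose Chow groups are computed on nonsingular varieties, and then set $u=0$.

By Riemann--Roch, the class of the graph is a polynomial in the homogeneous components of $\int_S\ch(\CG)^\vee\,\overline\ch(\CF)\,\td(S)$. Here $\overline\ch(\CF)\,\td(S)$ is the pushforward of $\gamma^{-1}\bXi$ to $X\times S$. Hence the graph, as a correspondence, maps $\Chow^*(Y\times T)$ into the span of the tautological classes. This map is restriction to $Y^\circ\times T$ followed by $\phi_*$, so it is surjective.
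\end{proof}

The family $C\times T\to B\times T$ is unimodular, and its triple is the product of \eqref{triple} with $[T]$. Let $\mu_a$ denote multiplication by $a\in\Chow^*(X\times T)$. Since $(h_0+g)1=0$, Propositions \ref{p:taut} and \ref{p:gen} give
\[
[h_0,\mu_a]=\mu_{(h_0+g)a}\in\Chow_*\big(T\times(X\times_BX)\big)
\]
for every $a$. When $T$ is a point, this says that $h_0+g$ is a derivation of $\Chow^*(X)$. When $T=X$ and $a$ is the class of the diagonal, $\mu_a$ is the small diagonal, and the identity becomes
\[
(h_0+g)\circ[\Delta^{\mathrm{sm}}]=[\Delta^{\mathrm{sm}}]\circ\big((h_0+g)\times\mathrm{id}+\mathrm{id}\times(h_0+g)\big)
\]
in $\Chow_*(X\times(X\times_BX))$. Composing with $\fp_k$ on the left and $\fp_i\times\fp_j$ on the right proves Theorem \ref{th:surf}.\qed

\end{document}
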